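# Finite global dimension is undecidable for tiled orders and finite-dimensional algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm decides, from its exponent matrix, whether a tiled order has finite global dimension, even when all exponents lie in $\{0,1,2\}$. No computable function of $n$ bounds the finite global dimensions of tiled orders in $n\times n$ matrices. Tarsy had conjectured the bound $n-1$. Both results have counterparts for finite-dimensional algebras over every field, so Schofield's bound on global dimension cannot be made effective. We also construct a tiled order of infinite finitistic dimension.

## 1. Introduction

Let $\mathcal O$ be a discrete valuation ring with uniformizer $\pi$, residue field $k$ and fraction field $K$. An *exponent matrix* is an $n\times n$ matrix $a$ of nonnegative integers with $a_{ii}=0$ and $a_{ij}+a_{jl}\ge a_{il}$. These are the integer points of the cone of quasi-semimetrics studied by Dokuchaev, Mandel and Plakhotnyk [DMP]. Each defines a *tiled order*
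$$\Lambda_{\mathcal O}(a)=(\pi^{a_{ij}}\mathcal O)_{i,j}\subseteq M_n(K).$$
Two basic problems are to determine which exponent matrices give finite global dimension, and to bound that dimension in terms of $n$.

### Previous results

Tarsy [Ta] conjectured in 1970 that an order of finite global dimension in $M_n(K)$ has global dimension at most $n-1$. Jategaonkar proved this for triangular tiled orders [J1]. She also classified the tiled orders of finite global dimension for $n=4$, and showed that for each $n$ there are finitely many up to conjugacy [J2]. So some bound in terms of $n$ exists.

Fujita [Fu] found tiled orders of global dimension $n$. Jansen and Odenthal [JO] reached $2n-8$, the fastest growth I know of in the literature. Huisgen-Zimmermann [Hu, §4] records the problem of finding a bound to replace Tarsy's. She also makes a conjecture on repetition indices which implies that every tiled order has finite finitistic dimension [Hu, §5].

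For finite-dimensional algebras $A$ over a field, Schofield [Sc] proved non-constructively that finite global dimension is bounded by a function of $\dim A$. See [HZ] and [Hu, §4] for the problem of explicit bounds. Recently OpenAI [OA] constructed a finite-dimensional algebra of infinite little finitistic dimension over $\mathbb C$. That paper also reports a companion example over extensions of a rational function field of characteristic two.

### New results

A Turing machine is *mortal* if it halts from every state and every two-sided infinite tape. Hooper [Ho] proved that mortality is undecidable.

**Theorem A.** *There is an algorithm that assigns to each Turing machine an exponent matrix $a$ with entries in $\{0,1,2\}$ such that, for every discrete valuation ring $\mathcal O$,*
$$\operatorname{gldim}\Lambda_{\mathcal O}(a)<\infty\iff\text{the machine is mortal}.$$
*Hence, for every $\mathcal O$, finiteness of the global dimension of tiled orders is undecidable. Moreover, no computable function of $n$ bounds the finite global dimensions of the tiled orders in $M_n(K)$ with exponents in $\{0,1,2\}$.*

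For exponents in $\{0,1\}$ the problem is decidable (Section 7), so the range of exponents is optimal.

**Theorem B.** *Let $k$ be any field. It is undecidable whether a finite-dimensional $k$-algebra, given by structure constants in $\{0,1\}$, has finite global dimension. No computable function of $\dim_kA$ bounds the finite global dimensions of such algebras $A$. Both statements hold already for monoid algebras of finite monoids.*

**Theorem C.** *There is an exponent matrix $a$ with entries in $\{0,1,2\}$ such that, for every $\mathcal O$, the order $\Lambda_{\mathcal O}(a)$ has finitely generated modules of arbitrarily large finite projective dimension. Over every field there is a finite-dimensional algebra with the same property.*

Theorem C disproves the conjecture in [Hu, §5].

### Method and credit

We construct a finite poset $P$ and complexes $F_0,F_1,G_0,G_1$ of bimodules over its incidence algebra such that
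$$G_b\otimes^{\mathbf L}_{\mathbb ZP}F_c\;\cong\;\begin{cases}\mathbb ZP\oplus\mathbb ZP[3]&\text{if }b=c,\\0&\text{if }b\ne c.\end{cases}\tag{1}$$
Thus $F_c$ acts like pushing the bit $c$ on a stack, and $G_b$ like popping the bit $b$. Two stacks simulate a Turing machine.

To lift a diagram from a localization we use the method of [OA]: replace a formal summand $Y$ by $Y\oplus Y[3]$, clear denominators, and rectify a two-dimensional diagram. Encoding a presentation on three vertices goes back to [NRS].

The functor in [OA] is computed on a special class of modules. That suffices for finitistic dimension, but finite global dimension requires control of every module. The new idea is self-reference. Our poset $P$ has height two, and it simulates *every* poset of height two at the level of bimodules (Theorem 3.3). Applying this to $P\sqcup P$ gives (1).

## 2. Conventions

Posets are finite and nonempty. A poset has *height at most two* if it has no chain of four elements. For a commutative ring $R$, the incidence algebra $RP$ is spanned by the matrix units $E_{pq}$ with $p\ge q$. Left modules are functors on $P$, and $RP$–$RQ$-bimodules are functors on $P\times Q^{\rm op}$.

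Complexes are graded homologically, and $[s]$ moves degree $0$ to degree $s$. From now on, juxtaposition of modules and bimodule complexes over incidence algebras denotes derived tensor product, and $X^r$ is a derived tensor power. The normalized bar resolution of $RP$ by projective bimodules has degree $r$ term
$$\bigoplus_{p_0<\dots<p_r}RP\,E_{p_rp_r}\otimes_RE_{p_0p_0}RP.\tag{2}$$

To reach tiled orders in all characteristics, we need complexes that come from spaces. For a poset $I$, let $\mathcal S(I)$ be the $\infty$-category of functors from $I$ to finite spectra. We use the following standard facts; see [Lu, Chapter 1].

* $\mathcal S(I)$ is stable, so its homotopy category $h\mathcal S(I)$ is triangulated. An object of $\mathcal S(C\times I)$ is a map of simplicial sets from the nerve of $C$ to $\mathcal S(I)$.
* Integral chains give an exact functor $\operatorname{ch}:h\mathcal S(I)\to D(\mathbb ZI)$. It is compatible with restriction along maps of posets, and with natural transformations between such maps. It sends the suspension spectrum of a diagram of pointed spaces to its reduced chain complex.
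* Let $h_i\in\mathcal S(I)$ be the sphere spectrum at all $j\ge i$ and zero elsewhere. Then $\operatorname{Hom}(h_i[r],\mathbb X)=\pi_r\mathbb X(i)$.

Call a complex of $\mathbb ZP$–$\mathbb ZQ$-bimodules *geometric* if it is quasi-isomorphic to $\operatorname{ch}\mathbb X$ for some $\mathbb X\in\mathcal S(P\times Q^{\rm op})$.

## 3. A universal poset

### A monoid with switchable relations

Let $M$ be the monoid with generators $d$, $m$ and $t_\nu,t_\nu^{-1},e_\nu,x_\nu$ for $\nu=1,2,3$, subject to the following relations. We write $t=t_1t_2t_3$ and $e=e_1e_2e_3$.

* **(M1)** $t_\nu t_\nu^{-1}=t_\nu^{-1}t_\nu=1$ and $e_\nu^2=e_\nu$.
* **(M2)** For $\mu\neq\nu$, both $t_\mu$ and $e_\mu$ commute with $t_\nu$, $e_\nu$ and $x_\nu$.
* **(M3)** $dt=td$, $\;de=e$, and $x_1d=x_2d=x_3d$.
* **(M4)** $mx_1x_2=mx_3$.

As in groups of Baumslag or Abels type, conjugation by the $t_\nu$ produces infinitely many relations from these. For integers $i,j,l$, put $\gamma=t_1^it_2^jt_3^l$ and
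$$x_\nu(i)=t_\nu^{-i}x_\nu t_\nu^i,\qquad u_i=x_1(i)e,\qquad m_{ijl}=e\gamma^{-1}m\gamma e.$$

**Lemma 3.1.** *In $M$ we have $eu_i=u_i=u_ie$ and $m_{ijl}\,u_iu_j=m_{ijl}\,u_l$.*

*Proof.* By (M2) and (M3),
$$x_\nu(i)e=t^{-i}x_\nu t^ide=t^{-i}(x_\nu d)t^ie,$$
which is independent of $\nu$. So $u_i=x_\nu(i)e$ for every $\nu$. Choosing $\nu\ne\mu$ shows that $e_\mu u_i=u_i$. Hence $eu_i=u_i$, and clearly $u_ie=u_i$.

Conjugating (M4) gives $\gamma^{-1}m\gamma\,x_1(i)x_2(j)=\gamma^{-1}m\gamma\,x_3(l)$. Multiply by $e$ on the left and on the right, and use
$$x_1(i)x_2(j)e=x_1(i)eu_j=eu_iu_j,\qquad x_3(l)e=eu_l.\qquad\square$$

Thus making $m_{ijl}$ invertible on the image of $e$ switches on the relation $u_iu_j=u_l$.

### The poset $P$

Let $\Gamma\subset M$ consist of $1$, the generators, and the values of all prefixes of the words in the defining relations. This set is finite. Suppose that a map $\theta$ from $\Gamma$ to a monoid satisfies $\theta(1)=1$, and $\theta(\alpha\beta)=\theta(\alpha)\theta(\beta)$ whenever $\alpha,\beta,\alpha\beta\in\Gamma$. Then $\theta$ respects the defining relations, so it extends to a homomorphism on $M$.

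Let $P$ be the face poset of the two-dimensional cell complex with

* vertices $0,1,2$;
* an edge $(j,i;\alpha)$ with ends $i,j$ and label $\alpha$, for all $0\le i<j\le2$ and $\alpha\in\Gamma$;
* a triangle with edges $(2,1;\alpha)$, $(1,0;\beta)$, $(2,0;\alpha\beta)$, whenever $\alpha,\beta,\alpha\beta\in\Gamma$.

This poset has height two and is fixed from now on, except in the general statements of Section 4.

For $\sigma\le\tau$ in $P$, define $\lambda(\tau,\sigma)\in M$ as follows. It is $1$ if $\sigma$ and $\tau$ have the same largest vertex. Otherwise it is the label of the edge of $\tau$ joining their largest vertices. The condition on triangles gives $\lambda(\rho,\tau)\lambda(\tau,\sigma)=\lambda(\rho,\sigma)$. So $\lambda$ is a functor from $P$ to the one-object category $M$.

**Lemma 3.2.** *Let $\Psi$ be a functor from $P$ to any category. Suppose that $\Psi(\tau,\sigma):\Psi(\sigma)\to\Psi(\tau)$ is invertible whenever $\lambda(\tau,\sigma)=1$. Then there is a homomorphism $\theta:M\to\operatorname{End}\Psi(0)$, whose construction commutes with composing $\Psi$ with further functors. If $\Psi$ is obtained from an action of $M$ through $\lambda$, then $\theta$ is that action.*

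*Proof.* For an edge $\epsilon=(j,i;\alpha)$, put $\phi_{ji}(\alpha)=\Psi(\epsilon,j)^{-1}\Psi(\epsilon,i)$. Each $\phi_{ji}(1)$ is invertible. If a triangle $\rho$ contains $\epsilon$, then $\Psi(\rho,j)\phi_{ji}(\alpha)=\Psi(\rho,i)$. Since $\Psi(\rho,2)$ is invertible, we get
$$\phi_{21}(\alpha)\phi_{10}(\beta)=\phi_{20}(\alpha\beta).$$
Put $\theta(\beta)=\phi_{20}(1)^{-1}\phi_{20}(\beta)$. The case $\alpha=1$ gives $\theta(\beta)=\phi_{10}(1)^{-1}\phi_{10}(\beta)$. The case $\beta=1$ gives $\phi_{21}(\alpha)=\phi_{20}(\alpha)\phi_{10}(1)^{-1}$. Hence $\phi_{20}(\alpha\beta)=\phi_{20}(\alpha)\theta(\beta)$, so $\theta(\alpha\beta)=\theta(\alpha)\theta(\beta)$. Thus $\theta$ extends to $M$. The other assertions follow from the formulas. $\square$

### Universality

**Theorem 3.3.** *For every poset $C$ of height at most two, there are a geometric $\mathbb ZP$–$\mathbb ZC$-bimodule $F$, free of finite rank over $\mathbb ZC$, and a geometric complex $G$ of $\mathbb ZC$–$\mathbb ZP$-bimodules, such that*
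$$GF\cong\mathbb ZC\oplus\mathbb ZC[3]$$
*in the derived category of $\mathbb ZC$-bimodules.*

*Proof.* **Step 1: the bimodule $F$.** List the basis elements $E_{cb}$ of $\mathbb ZC$ as $s_0,\dots,s_{n-1}$. Let $W$ be the free right $\mathbb ZC$-module with basis $\langle\mathbf i\rangle$, where $\mathbf i=(i_1,i_2,i_3)\in(\mathbb Z/n)^3$. Define $\mathbb ZC$-linear operators on $W$ as follows.

* $t_\nu$ adds $1$ to $i_\nu$.
* $x_\nu\langle\mathbf i\rangle=\langle\mathbf i\rangle s_{i_\nu}$.
* $e_\nu$ fixes $\langle\mathbf i\rangle$ if $i_\nu=0$, and kills it otherwise.
* $d$ fixes $\langle\mathbf i\rangle$ if $i_1=i_2=i_3$, and kills it otherwise.
* $m$ fixes $\langle\mathbf i\rangle$ if $s_{i_1}s_{i_2}=s_{i_3}$, and kills it otherwise.

Relations (M1)–(M4) hold on each basis vector, so $M$ acts on $W$. The element $e$ projects onto $\langle\mathbf 0\rangle\mathbb ZC$. The element $u_i$ sends $\langle\mathbf0\rangle$ to $\langle\mathbf0\rangle s_i$ and kills the other basis vectors. If $s_is_j=s_l$, then $m_{ijl}$ acts as $e$.

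Let $F$ be the functor on $P$ with value $W$ everywhere and with structure maps given by $\lambda$. The generators of $M$ and the matrix units of $\mathbb ZC$ send each $\langle\mathbf i\rangle s_j$ to another such element or to zero. So $F$ is the reduced linearization of a diagram of finite pointed sets on $P\times C^{\rm op}$. In particular $F$ is geometric.

**Step 2: a copy of $C$ in a quotient category.** Put $\mathcal T=h\mathcal S(P^{\rm op})$. Define an exact functor from $\mathcal T$ to the derived category of right $\mathbb ZC$-modules by
$$\Phi(\mathbb Y)=\operatorname{ch}(\mathbb Y)\otimes^{\mathbf L}_{\mathbb ZP}F.$$
Let $\mathcal V=\mathcal T/\ker\Phi$ be the Verdier quotient. The induced functor $\Phi$ on $\mathcal V$ reflects isomorphisms, because a cone killed by $\Phi$ is zero in $\mathcal V$.

The objects $h_p\in\mathcal T$ form a functor on $P$, with $\operatorname{ch}h_p=E_{pp}\mathbb ZP$. Its composite with $\Phi$ is $F$. So $h_\sigma\to h_\tau$ is invertible in $\mathcal V$ whenever $\lambda(\tau,\sigma)=1$. Lemma 3.2 gives a homomorphism
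$$\theta:M\to\operatorname{End}_{\mathcal V}(h_0)$$
which $\Phi$ carries to the action on $W$.

Suppose $s_is_j=s_l$. Then $\Phi$ sends $\theta(m_{ijl})+1-\theta(e)$ to the identity, so this endomorphism is invertible in $\mathcal V$. By Lemma 3.1 it annihilates $\theta(u_i)\theta(u_j)-\theta(u_l)$ from the left. Therefore
$$\theta(u_i)\theta(u_j)=\theta(u_l).$$
Write $y_{cb}=\theta(u_i)$ when $s_i=E_{cb}$. We have shown that $y_{cb}y_{bb'}=y_{cb'}$ for $c\ge b\ge b'$.

Let $\mathcal V^\natural$ be the idempotent completion of $\mathcal V$. It is triangulated and contains $\mathcal V$ as a full triangulated subcategory [BS]. The functor $\Phi$ extends to it, since idempotents split in the derived category. The images $Y(c)$ of the idempotents $y_{cc}$, with the maps $y_{cb}$, form a functor $Y:C\to\mathcal V^\natural$. By Step 1,
$$\Phi Y(c)\cong E_{cc}\mathbb ZC,\quad\text{naturally in }c.\tag{3}$$

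**Step 3: leaving the idempotent completion.** The cone $D$ of $1-y_{cc}$ lies in $\mathcal V$ and is isomorphic to $Y(c)\oplus Y(c)[1]$. Consider the map $D[1]\to D$ that is the identity on the common summand $Y(c)[1]$ and zero elsewhere. Its cone lies in $\mathcal V$ and is isomorphic to $Y(c)\oplus Y(c)[3]$. By fullness, the functor $Y\oplus Y[3]$ is isomorphic to a functor $Y':C\to\mathcal V$.

**Step 4: clearing denominators.** We lift $Y'$, up to isomorphism, to a functor $\widetilde Y:C\to\mathcal T$. Call a morphism of $\mathcal T$ a *denominator* if it becomes invertible in $\mathcal V$.

Let $c$ be maximal in $C$, and suppose by induction that the lift exists on $C\setminus\{c\}$. By the calculus of fractions, the finitely many maps $\widetilde Y(b)\to Y'(c)$ in $\mathcal V$, for $b<c$, can be written as $\delta^{-1}\psi_b$ with a common denominator $\delta:Y'(c)\to Y''$. The finitely many equations
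$$\psi_b\circ\widetilde Y(b,b')=\psi_{b'}\qquad(b'<b<c)$$
hold in $\mathcal V$. Hence they hold in $\mathcal T$ after composing with one more denominator $Y''\to Y'''$. Put $\widetilde Y(c)=Y'''$.

**Step 5: coherence.** For each $b<c$, choose an edge of $\mathcal S(P^{\rm op})$ representing $\widetilde Y(c,b)$. For each chain of three elements, choose a 2-simplex witnessing the corresponding composition.

The nerve of $C$ has no nondegenerate simplices above dimension two, and faces of its nondegenerate simplices are nondegenerate. So these choices define a map from the nerve to $\mathcal S(P^{\rm op})$, that is, an object $\mathbb G\in\mathcal S(C\times P^{\rm op})$. Put $G=\operatorname{ch}\mathbb G$.

We have $E_{cc}GF\cong\Phi\widetilde Y(c)$, naturally in $c$. By (3), the homology of $GF$ is the bimodule $\mathbb ZC$ in degrees $0$ and $3$, and is zero elsewhere. The obstruction to splitting lies in the bimodule extension group $\operatorname{Ext}^4(\mathbb ZC,\mathbb ZC)$. This group vanishes because the resolution (2) has length at most two. $\square$

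**Corollary 3.4.** *There are geometric complexes $F_0,F_1,G_0,G_1$ of $\mathbb ZP$-bimodules satisfying (1). The $F_c$ are ordinary bimodules, free of finite rank on the right.*

*Proof.* Take $C=P\sqcup P$. Decompose $F$ and $G$ using the two central idempotents of $\mathbb ZC=\mathbb ZP\times\mathbb ZP$. $\square$

## 4. Correspondences

In this section $P$ and $Q$ are arbitrary posets. A *correspondence* from $Q$ to $P$ is a tuple $\mathbf Z=(Z,U,f,g)$, where $Z$ is a poset, $U\subseteq Z$ is a down-set, and $f:Z\to Q$ and $g:Z\to P$ preserve order. It defines a $\mathbb ZP$–$\mathbb ZZ$-bimodule and a $\mathbb ZZ$–$\mathbb ZQ$-bimodule:
$$L=\frac{\operatorname{span}\{E_{pz}:p\ge g(z)\}}{\operatorname{span}\{E_{pz}:p\ge g(z),\ z\in U\}},\qquad N=\operatorname{span}\{E_{zq}:f(z)\ge q\}.$$
Put $X(\mathbf Z)=L\otimes^{\mathbf L}_{\mathbb ZZ}N$.

Compute this product with (2). Its $(p,q)$ component has as a basis the chains $z_0<\dots<z_r$ with $f(z_0)\ge q$, $g(z_r)\le p$ and $z_r\notin U$. So it is the relative chain complex of order complexes
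$$C_*(Z_{pq},\,Z_{pq}\cap U),\qquad Z_{pq}=\{z:g(z)\le p,\ f(z)\ge q\}.\tag{4}$$
The bimodule structure is given by inclusions.

**Lemma 4.1.** *Every geometric complex of $\mathbb ZP$–$\mathbb ZQ$-bimodules is, up to shift, quasi-isomorphic to $X(\mathbf Z)$ for some correspondence $\mathbf Z$.*

*Proof.* Put $I=P\times Q^{\rm op}$, and let $\mathbb X\in\mathcal S(I)$.

First, $\mathbb X$ is built from zero by finitely many cell attachments, that is, by taking cofibers of maps from objects $h_i[r]$. Indeed, the diagrams so built are closed under extensions, and they include $\mathbb X(i)\wedge h_i$. Fix a linear extension of $I$, and let $i$ be its first element with $\mathbb X(i)\ne0$. The cofiber of $\mathbb X(i)\wedge h_i\to\mathbb X$ vanishes on a longer initial segment. The claim follows by induction.

Next, some shift of $\mathbb X$ is the suspension spectrum of a diagram $(\Delta_i)_{i\in I}$ of subcomplexes of a finite simplicial complex, increasing with $i$ and sharing a base vertex $*$. We prove this by induction on the cells. Such diagrams are closed under suspension, by joining with two points. The attaching map of the next cell is a class in a stable homotopy group of some $\Delta_i$. After enough suspensions it is represented by a pointed map from a sphere to $\Delta_i$, which we may take to be simplicial. Attach its simplicial mapping cone [Ha, §2.C] to every $\Delta_j$ with $j\ge i$. This realizes the cofiber.

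Finally, let $Z$ be the set of triples $(p,\sigma,q)$ with $\sigma$ a nonempty simplex of $\Delta_{(p,q)}$. Order it componentwise, using the order of $P$, inclusion, and the order of $Q$. Let $g$ and $f$ be the outer projections, and let $U$ be the down-set where $\sigma=*$.

The projection $(p',\sigma,q')\mapsto\sigma$ maps $Z_{pq}$ to the face poset of $\Delta_{(p,q)}$, naturally in $(p,q)$. It has the homotopy inverse $\sigma\mapsto(p,\sigma,q)$, because
$$(p',\sigma,q')\le(p,\sigma,q')\ge(p,\sigma,q)\quad\text{in }Z_{pq}.$$
These maps and homotopies preserve the condition $\sigma=*$. So (4) is naturally quasi-isomorphic to $C_*(\Delta_{(p,q)},*)$. $\square$

## 5. From a correspondence to an algebra and a tiled order

Fix a correspondence $\mathbf Z$ from $Q$ to itself, and a field $k$. In this section $L$, $N$ and $X=X(\mathbf Z)$ have coefficients in $k$. Put
$$B=kQ\times kZ,\qquad T=L\oplus N,\qquad A=A_k(\mathbf Z)=B\ltimes T.$$
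Thus $A=B\oplus T$, and the product of any two elements of $T$ is zero. The next lemma is a case of known formulas for trivial extensions; see [MY, OA].

**Lemma 5.1.** *Let $Y$ be a finite-dimensional $kQ$-module, regarded as an $A$-module.*

1. *If $X^rY\ne0$, then $\operatorname{pd}_AY\ge2r$. If $X^rY=0$ for some $r$, then $\operatorname{pd}_AY<\infty$.*
2. *If $X^r\neq0$, then $\operatorname{gldim}A\ge2r$. If $X^r=0$ for some $r$, then $\operatorname{gldim}A<\infty$.*

*Proof.* Write $B=S\oplus\mathfrak r$, where $S$ is the diagonal subalgebra and $\mathfrak r$ is the radical. Let $Y$ be any finite-dimensional $B$-module. Then $\operatorname{Tor}^A_*(S,Y)$ is the homology of the bar complex
$$\bigoplus_{j\ge0}(\mathfrak r\oplus T)^{\otimes_Sj}\otimes_SY.$$
The differential preserves the number of factors from $T$. The summand with $r$ such factors is the iterated bar complex computing $S\otimes_B^{\mathbf L}T^rY$, shifted by $r$.

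This summand lies in degrees at least $r$. It is finite-dimensional, because $\mathfrak r^{\otimes_Sj}=0$ for large $j$. By Nakayama's lemma applied to the lowest homology, it is acyclic exactly when $T^rY=0$. So $T^rY\neq0$ implies $\operatorname{pd}_AY\ge r$, and $T^rY=0$ implies $\operatorname{pd}_AY<\infty$.

Now $T^{2r}\cong X^r\oplus NX^{r-1}L$ for $r\ge1$, and $T^{2r}Y\cong X^rY$ when $Y$ is a $kQ$-module. This proves part 1. Taking $Y=kQ$ gives the first half of part 2. If $X^r=0$, then $T^{2r+2}=0$, so every simple $A$-module has finite projective dimension. $\square$

We now define a matrix $a=a(\mathbf Z)$ indexed by $Q\sqcup Z\sqcup\{v,w\}$. Here $\chi(\cdot)$ is $1$ if the condition holds and $0$ otherwise.
$$
\begin{array}{c|cccc}
a_{ij}&j=q'&j=z'&j=v&j=w\\ \hline
i=q&\chi(q\not\ge q')&1+\chi\big(z'\notin U\text{ and }q\not\ge g(z')\big)&1&2\\
i=z&\chi(f(z)\not\ge q')&\chi(z\not\ge z')&1&1\\
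i=v&0&\chi(z'\notin U)&0&1\\
i=w&0&0&0&0
\end{array}
$$

**Lemma 5.2.** *The matrix $a$ is an exponent matrix. Let $\mathcal O$ have residue field $k$, and put $\Lambda=\Lambda_{\mathcal O}(a)$. Then $A$ is a quotient of $\Lambda$, and*
$$\operatorname{gldim}A\le\operatorname{gldim}\Lambda\le\operatorname{gldim}A+2.$$
*Moreover, $\operatorname{pd}_AY\le\operatorname{pd}_\Lambda Y\le\operatorname{pd}_AY+1$ for every $A$-module $Y$.*

*Proof.* *Triangle inequalities.* The relation $a_{ij}=0$ is transitive, because $f$ preserves order and $U$ is a down-set. All entries are at most $2$. So it remains to show that, when $a_{il}=2$,
$$a_{ij}=0\Rightarrow a_{jl}=2\qquad\text{and}\qquad a_{jl}=0\Rightarrow a_{ij}=2.$$
Here $i\in Q$, and either $l=w$, or $l\in Z\setminus U$ with $i\not\ge g(l)$. If $a_{ij}=0$, then $j\in Q$ and $j\le i$, so $a_{jl}=2$. If $a_{jl}=0$, then either $j=w$, or $j\ge l$ in $Z$. In both cases $a_{ij}=2$.

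*The quotient.* Put $\varepsilon=E_{vv}+E_{ww}$ and $J=\Lambda\varepsilon\Lambda$. The exponents of $J$ are
$$\min(a_{iv}+a_{vj},\ a_{iw}+a_{wj}).$$
They equal $a_{ij}$ if $i$ or $j$ lies in $\{v,w\}$. They equal $1+\chi(z'\notin U)$ at position $(q,z')$, and $1$ at all remaining positions. So $\Lambda/J$ is a $k$-algebra with basis
$$E_{qq'}\ (q\ge q'),\qquad E_{zz'}\ (z\ge z'),\qquad E_{zq}\ (f(z)\ge q),\qquad \pi E_{qz}\ (q\ge g(z),\ z\notin U).$$
These span $kQ$, $kZ$, $N$ and $L$. Products between the last two families lie in $J$. Thus $\Lambda/J\cong A$.

*Dimensions.* We use the classical method of factoring out a projective idempotent ideal; compare [KK, Fu]. The order
$$H=\varepsilon\Lambda\varepsilon=\begin{pmatrix}\mathcal O&\pi\mathcal O\\\mathcal O&\mathcal O\end{pmatrix}$$
is hereditary. Let $V$ be a $\Lambda$-lattice, that is, a finitely generated $\Lambda$-module without $\mathcal O$-torsion. Then $\varepsilon V$ is projective over $H$, so $\Lambda\varepsilon\otimes_H\varepsilon V$ is projective over $\Lambda$. Its surjection onto $JV$ becomes an isomorphism over $K$, and hence is an isomorphism. So $JV$ is projective. In particular $J$ is projective on the left, and by symmetry on the right.

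Therefore $\operatorname{pd}_\Lambda A\le1$, which gives $\operatorname{pd}_\Lambda Y\le\operatorname{pd}_AY+1$. Since $J$ is idempotent and kills $Y$, we have $J\otimes_\Lambda Y=0$. Hence $\operatorname{Tor}_i^\Lambda(A,Y)=0$ for all $i>0$. So $A\otimes_\Lambda-$ turns a projective resolution of $Y$ over $\Lambda$ into one over $A$. This gives $\operatorname{pd}_AY\le\operatorname{pd}_\Lambda Y$, and the lower bound for $\operatorname{gldim}\Lambda$.

Finally, the sequence $0\to JV\to V\to V/JV\to0$ shows that every lattice has projective dimension at most $\operatorname{gldim}A+1$. Left ideals are lattices, so $\operatorname{gldim}\Lambda\le\operatorname{gldim}A+2$. $\square$

## 6. Proofs of the main theorems

Apply Lemma 4.1 to fix four correspondences from $P$ to $P$ that represent shifts of $F_0,F_1,G_0,G_1$. These are finite objects, independent of the machine and the field. The algorithms below contain them as constants. Relation (1) remains true after derived extension of scalars to any field $k$.

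### Two-stack programs

A *stack* is an infinite binary sequence $\omega$. Put $\operatorname{push}_b(\omega)=b\omega$, and let $\operatorname{pop}_b$ be the inverse partial map.

A *program* is a finite directed graph in which each edge is labelled by a push or a pop on one of two stacks. A path is *executable* if the composite of its partial maps is defined on some pair of stacks. The program is *bounded* if its executable paths have bounded length. The following simulation is standard.

**Lemma 6.1.** *From a Turing machine one can compute a program that is bounded if and only if the machine is mortal.*

*Proof.* By compactness of the space of tapes, a machine is mortal if and only if its runs have bounded length. Enlarge the alphabet to $\{0,1\}^\ell$, with $\ell\ge1$, by adding symbols on which the machine halts. This does not affect mortality.

Store the cells to the left of the head in a left stack. Store the scanned cell and the cells to its right in a right stack. Pushing or popping a symbol takes $\ell$ edges. A transition that reads $\alpha$ and writes $\beta$ is implemented by paths from the old state to the new state, with new interior vertices:

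* If the head stays, pop $\alpha$ from the right and push $\beta$ on the right.
* If it moves right, pop $\alpha$ from the right and push $\beta$ on the left.
* If it moves left, use one path for each symbol $\gamma$. Pop $\alpha$ from the right, push $\beta$ on the right, pop $\gamma$ from the left, and push $\gamma$ on the right.

Every run gives an executable path. Conversely, a long executable path describes a run after fewer than $4\ell$ edges are deleted at each end. $\square$

**Lemma 6.2.** *From a program one can compute a correspondence $\mathbf Z$ from a poset $Q$ to itself with the following property. Over every field, and for every $r\ge1$, we have $X(\mathbf Z)^r\ne0$ if and only if the program has an executable path of length $r$.*

*Proof.* First consider a word in the operations on one stack. Associate to it the product obtained by replacing $\operatorname{push}_c$ by $F_c$ and $\operatorname{pop}_b$ by $G_b$. We claim that this product is nonzero exactly when the word defines a nonempty partial map.

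The composite $\operatorname{pop}_b\operatorname{push}_c$ is the identity if $b=c$ and is empty otherwise. By (1), a factor $G_bF_c$ with $b\ne c$ makes the product zero, and deleting a factor $G_bF_b$ does not change whether it is zero. So it suffices to treat products
$$F_{c_1}\cdots F_{c_i}G_{b_1}\cdots G_{b_j}.$$
The corresponding partial map is nonempty. Multiply the product by $G_{c_i}\cdots G_{c_1}$ on the left and by $F_{b_j}\cdots F_{b_1}$ on the right. The result is a nonempty sum of shifts of $kP$, so the product is nonzero. This proves the claim.

Let $\mathsf V$ be the vertex set of the program, regarded as an antichain, and put $Q=\mathsf V\times P\times P$. Consider an edge $s\to s'$ acting on the first stack, and let $(Z,U,f,g)$ be the fixed correspondence for its operation. Assign to the edge the poset $Z\times P$, the down-set $U\times P$, and the maps
$$(z,p)\mapsto(s,f(z),p),\qquad(z,p)\mapsto(s',g(z),p).$$
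For the second stack, exchange the two factors $P$. Let $\mathbf Z$ be the disjoint union over all edges. (If there are no edges, take $Z=U$ to be a point.)

Then $X(\mathbf Z)$ is a direct sum over the edges. The summand for $s\to s'$ lies in the block $(s',s)$. Up to shift, it is the external tensor product of $kP$ with the relevant $F_c$ or $G_b$.

Consequently $X(\mathbf Z)^r$ is a direct sum over the paths of length $r$. The summand for a path is a shift of $X_1\otimes_kX_2$, where $X_\nu$ is the product associated with its operations on stack $\nu$. By the Künneth formula and the claim, this summand is nonzero exactly when the path is executable. $\square$

### Proof of Theorems A and B

Given a Turing machine, compute the program of Lemma 6.1 and the correspondence $\mathbf Z$ of Lemma 6.2. Then compute the exponent matrix $a(\mathbf Z)$ and the multiplication table of $A=A_k(\mathbf Z)$. Neither depends on $k$ or $\mathcal O$. Put $\Lambda=\Lambda_{\mathcal O}(a(\mathbf Z))$.

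By Lemmas 5.1 and 5.2, if the program is bounded, then $A$ and $\Lambda$ have finite global dimension. If it has an executable path of length $r$, then
$$\operatorname{gldim}\Lambda\ge\operatorname{gldim}A\ge2r.\tag{5}$$
So each global dimension is finite exactly when the machine is mortal. Hooper's theorem gives undecidability.

Suppose that a computable function of the matrix size, or of $\dim_kA$, bounded the finite global dimensions. Evaluate it on our example to get a number $r$. By (5), the machine is mortal if and only if the program has no executable path of length $r+1$. This is a finite check, which contradicts Hooper's theorem.

Finally, the standard basis of $A$, together with $0$, is closed under multiplication. Adjoin a new identity to obtain a finite monoid. Its monoid algebra is isomorphic to $A\times k\times k$, which has the same global dimension as $A$. $\square$

### Proof of Theorem C

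Let $\mathbf Z$ be the fixed correspondence for $G_0$. Put $A=A_k(\mathbf Z)$ and $\Lambda=\Lambda_{\mathcal O}(a(\mathbf Z))$. The $F_c$ are free of finite rank on the right, so $Y_r=F_0^rF_1$ is an ordinary finite-dimensional left $kP$-module.

By (1), $G_0^rY_r$ is a nonempty sum of shifts of $F_1\neq0$, while $G_0^{r+1}Y_r=0$. Lemmas 5.1 and 5.2 give, for every $r$,
$$2r\le\operatorname{pd}_AY_r\le\operatorname{pd}_\Lambda Y_r<\infty.\qquad\square$$

## 7. Exponents 0 and 1

We include the following criterion, without claiming novelty, to show that the exponent $2$ is needed in Theorem A. If all entries of $a$ lie in $\{0,1\}$, declaring $i\ge j$ when $a_{ij}=0$ defines a preorder. Up to Morita equivalence we may assume that it is a poset $Q$.

**Proposition 7.1.** *In this case, $\Lambda=\Lambda_{\mathcal O}(a)$ has finite global dimension if and only if the order complex of $Q$ has zero reduced homology over $k$.*

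*Proof.* Let $V=\mathcal O^n$ and $I=\pi M_n(\mathcal O)$. Then $I\cong V^n$ as a left module, and $\Lambda/I=kQ$ has finite global dimension. All simple $\Lambda$-modules are $kQ$-modules. So $\operatorname{gldim}\Lambda$ is finite if and only if $\operatorname{pd}_\Lambda V$ is finite.

Take the resolution of $V$ over $\mathcal OQ\subseteq\Lambda$ given by (2), and induce it to $\Lambda$. This gives a bounded complex $D$ of projectives with a map to $V$. The quotient $D/ID$ resolves $V/\pi V$, and $ID=\pi V\otimes_{\mathcal O}C_*(Q;\mathcal O)$. Hence
$$\operatorname{cone}(D\to V)\simeq V\otimes_{\mathcal O}\widetilde C_*(Q;\mathcal O)[1].$$
If $\widetilde H_*(Q;k)=0$, this cone is acyclic, and $\operatorname{pd}V<\infty$.

Otherwise choose $h\ge0$ with $\widetilde H_h(Q;k)\neq0$. Let $S$ be the simple right module at a minimal element of $Q$. Then $S\otimes_\Lambda D$ is $k$ in degree zero, and it maps isomorphically onto $S\otimes_\Lambda V$. The cone formula and the Künneth formula now show that $\operatorname{Tor}^\Lambda_j(S,V)\ne0$ implies $\operatorname{Tor}^\Lambda_{j+h+1}(S,V)\ne0$. Starting from $j=0$, we get $\operatorname{pd}V=\infty$. $\square$
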